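\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Isom}{\operatorname{Isom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\title[Completeness of Killing fields]{Completeness of Killing fields on universal covers of compact Lorentz manifolds}
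\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Compact manifolds modeled on a homogeneous Lorentz space are known to be complete, as geometric structures, when the model is symmetric, three-dimensional, or a plane wave. We prove this for every model and in every dimension. It is a consequence of a theorem that assumes no homogeneity: every Killing field on the universal cover of a compact real-analytic Lorentz manifold is complete. In particular, a compact Lorentz manifold locally isometric to a geodesically complete homogeneous space is geodesically complete. The theorems of Carri\`ere, Klingler and Allout--Hanounah are special cases, and are not used in the proof.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The universal cover of a compact Riemannian manifold is geodesically complete, and so each of its Killing fields generates a global flow. In Lorentz signature this argument is not available. Geodesic completeness already fails for some locally homogeneous metrics on compact quotients of $\operatorname{SL}(2,\R)$ \cite{GL}.

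Geodesic completeness does hold under curvature assumptions. Carri\`ere \cite{Car} proved it for compact flat Lorentz manifolds, and Klingler \cite{Kli} in constant curvature. Leistner and Schliebner \cite{LS} treated pp-waves, and Mehidi and Zeghib \cite{MZ} Brinkmann spacetimes. After further cases were settled by Leistner and Munn \cite{LM}, Allout and Hanounah \cite{AH} proved it for all compact locally symmetric Lorentz manifolds. The geometry of these manifolds is studied further in \cite{All}.

For a general homogeneous model $(G,X)$, the natural question is whether the developing map of a compact $(G,X)$-manifold is a covering. Dumitrescu and Zeghib \cite{DZ} showed that it is in dimension three, by classifying the possible models. The answer is also positive for homogeneous plane waves, by Allout, Belkacem and Zeghib \cite{ABZ} in dimension three and by Hanounah and Mehidi \cite[Theorem 2.23]{HM} in every dimension.

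We show that the completeness of Killing fields requires no assumption on the curvature, the dimension or the size of the Killing algebra. Manifolds are connected and without boundary unless stated otherwise.

\begin{theorem}\label{main}
Let $M$ be a compact real-analytic Lorentz manifold. Then every Killing field on the universal cover $\widetilde M$ is complete.
\end{theorem}

Local Killing fields extend to $\widetilde M$ by analyticity. Thus the Lie algebra of $\Isom(\widetilde M)$ is the full algebra of local Killing fields of $M$.

\subsection{Locally homogeneous manifolds}
A metric is \textit{locally homogeneous} if its local Killing fields span every tangent space. Such a metric is analytic in a suitable atlas, so the next two statements need no regularity assumption.

\begin{cor}\label{cor: GX}
The universal cover of a compact locally homogeneous Lorentz manifold is homogeneous. If a Lie group $G$ acts transitively and isometrically on a Lorentz manifold $X$, then the developing map of every compact $(G,X)$-manifold is a covering of $X$.
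\end{cor}

So a compact $(G,X)$-manifold is geodesically complete if and only if $X$ is. In particular, the only property of symmetric spaces that matters in the theorem of \cite{AH} is that they are homogeneous and geodesically complete.

\begin{cor}\label{cor: geodesic}
A compact Lorentz manifold locally isometric to a geodesically complete homogeneous Lorentz manifold is geodesically complete.
\end{cor}

Besides symmetric spaces, this applies for instance to all naturally reductive Lorentz spaces.

\subsection{Ideas of the proof}
We show that an incomplete Killing orbit ends on a piece of totally geodesic lightlike hypersurface lying on the boundary of $\widetilde M$. The mechanism is Carri\`ere's discompacity argument \cite{Car}, in a form close to Zeghib's approximately stable hypersurfaces \cite{Zeg}. If suitable Killing fields are transverse to all these pieces, the pieces form a boundary on which $\pi_1(M)$ acts. A cohomological argument modeled on Goldman and Hirsch \cite{GH} then shows that $M$ has zero volume. This settles the locally homogeneous case, except in the presence of a de Sitter factor, where we use a divergence argument as in \cite{Kli,Fra}. In the general case we study the orbit of the curvature jet under the Lorentz group, in the spirit of Gromov \cite{Gro}. Either this orbit is closed, which leads to a compact locally homogeneous submanifold, or there is a lightlike vector whose images under local isometries stay bounded.

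\subsection{Beyond the analytic Lorentz setting}
Theorem \ref{main} does not extend to conformal fields, as the translations of Minkowski space on a Hopf manifold show. We do not know whether it holds for all smooth metrics. We also obtain nothing in higher signature, where the flat case is part of Markus' conjecture. Partial results in that direction can be found in \cite{Tho,Han,DGH1,DGH2}.

\section{Local isometries}\label{sec: local}

\begin{notation}
Let $(M,g)$ be a compact analytic Lorentz manifold of dimension $n\geq2$ and signature $(-,+,\dots,+)$. Put $N=\widetilde M$ and $\Gamma=\pi_1(M)$. Passing to a finite cover, we assume that $M$ is oriented and time-oriented. We fix a smooth unit future timelike field $\tau$ on $M$, and denote by $|\cdot|$ the norm of the Riemannian metric $g_0=g+2g(\tau,\cdot)^2$. The lift of $g_0$ to $N$ is complete, and every continuous $\Gamma$-invariant tensor is bounded.

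The symbols $\nabla$, $R$, $\exp$ and $\perp$ always refer to $g$. We denote by $\g$ the Killing algebra of $N$, by $\phi_K^t$ the local flow of $K\in\g$, and we put $\g(x)=\{K(x):K\in\g\}$. A \textit{local isometry} is an isometry between connected open subsets of $N$.

By compactness, we can fix $0<\rho<1/2$ with the following property. For every $z\in N$, the map $\exp_z$ embeds the ball $\{|w|<\rho\}$, and on this ball both $d\exp_z$ and parallel transport along radial geodesics change norms by a factor between $1/2$ and $2$.
\end{notation}

\begin{fact}[{\cite{Nom,Amo}, \cite[Ch.~VI]{KN}, \cite[Sect.~3]{Mel}}]\label{fact: analytic}
Local isometries and local Killing fields of $N$ are analytic. Moreover:
\begin{enumerate}
\item A Killing field on a connected open set extends uniquely to $N$. Hence every local isometry $\Phi$ induces an automorphism $\Phi^*$ of $\g$.
\item A linear isometry $T_xN\to T_yN$ sending $\nabla^jR_x$ to $\nabla^jR_y$ for all $j\geq0$ is the differential of a local isometry.
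\item View the components of all the $\nabla^jR$ as functions on the orthonormal frame bundle. A tangent vector annihilates all of them if and only if it is the value of the lift of an element of $\g$, and this element is unique.
\end{enumerate}
\end{fact}

\subsection{Stable lines}
Let $\ell\neq\ell'$ be lightlike lines in $T_xN$. The \textit{boost} $a_s=a_s^{\ell,\ell'}$ multiplies $\ell$ by $e^s$, multiplies $\ell'$ by $e^{-s}$, and is the identity on $(\ell+\ell')^\perp$. A tensor has \textit{weight} $j$ if $a_s$ multiplies it by $e^{js}$. Let $\mathsf U$ be the unipotent radical of the stabilizer of $\ell$ in $\operatorname{O}(T_xN)$. It fixes $\ell$ pointwise, it is transitive on the other lightlike lines, and its Lie algebra raises weights by one. So the following definition does not depend on $\ell'$.

\begin{defi}
A lightlike line $\ell\subset T_xN$ is \textit{stable} if none of the tensors $\nabla^jR_x$ has a non-zero component of negative weight.
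\end{defi}

Stable lines form a closed analytic subset of $\mathbb P(TN)$, invariant under local isometries.

Let $L:T_xN\to T_yN$ be a linear isometry such that $L^{-1}\tau=\cosh(s)\tau+\sinh(s)e$, where $s>0$ and $e\perp\tau$ is a unit vector. Put $\ell^\pm=\R(\tau\pm e)$. Then
\begin{equation}\label{polar}
L=k\circ a_{-s}^{\ell^+,\ell^-},
\end{equation}
where $k$ preserves both $g$ and $g_0$. In particular $\|L\|=e^s$, and $|Lw|\leq|w|$ for $w\in(\ell^+)^\perp$.

\begin{lemma}\label{diverging}
Let $x_i\to x$, and let $\Phi_i$ be local isometries defined near $x_i$ and preserving the time orientation. Put $\tau_i=(d_{x_i}\Phi_i)^{-1}\tau$. Assume that $\|d_{x_i}\Phi_i\|\to\infty$ and $\R\tau_i\to\ell$. Then $\ell$ is a stable lightlike line. If $w_i\in T_{x_i}N$ converges to $w$ and $|d\Phi_i(w_i)|$ is bounded, then $w\in\ell^\perp$.
\end{lemma}

\begin{proof}
Write $d_{x_i}\Phi_i$ as in \eqref{polar}. Then $s_i\to\infty$ and $\ell_i^+\to\ell$. Since $\nabla^jR$ is bounded on $N$, the tensors $a_{-s_i}\nabla^jR_{x_i}$ are bounded. So the components of negative weight of $\nabla^jR_{x_i}$ tend to zero, and $\ell$ is stable. Finally, $g(w_i,\tau_i)=g(d\Phi_i(w_i),\tau)$ is bounded while $|\tau_i|\to\infty$.
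\end{proof}

\subsection{A dichotomy}
Let $\cO_x$ be the set of images of $x$ under local isometries.

\begin{lemma}\label{dichotomy}
Let $\ell\subset T_xN$ be a stable line.
\begin{enumerate}
\item If $\ell'\neq\ell$ is also stable, there is $B\in\g$ with $B(x)=0$ and $d_x\phi_B^s=a_s^{\ell,\ell'}$. Moreover, $\cO_x$ is a closed analytic submanifold of $N$, possibly disconnected, with $T_y\cO_x=\g(y)$.
\item If $\ell$ is the only stable line at $x$ and $v\in\ell$, then $|d\Phi(v)|$ is bounded as $\Phi$ ranges over all local isometries defined at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathsf O=\operatorname{O}(T_xN)$ and $\mathbf R=(R_x,\dots,\nabla^rR_x)$. A decreasing sequence of algebraic groups is stationary, so we can choose $r$ such that the stabilizer $\mathsf H\subset\mathsf O$ of $\mathbf R$ fixes every $\nabla^jR_x$. For any lightlike line $\ell'\neq\ell$ we have the Iwasawa decomposition $\mathsf O=\mathsf{CAU}=\mathsf{CUA}$, where $\mathsf A=\{a_s^{\ell,\ell'}\}$ and $\mathsf C$ is the compact subgroup preserving $g_0$. The orbit $\mathsf U\mathbf R$ is closed, as is every orbit of a connected unipotent linear group \cite[Theorem 3.1.4]{CG}.

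(1) All the $\nabla^jR_x$ have weight zero, so $B$ exists by Fact \ref{fact: analytic}. Also $\mathsf O\mathbf R=\mathsf{CU}\mathbf R$ is closed.

View frames as linear isometries $p:T_xN\to T_yN$, and let $\mathcal Z$ be the closed set of frames that are differentials of local isometries. By Fact \ref{fact: analytic}(2), it is a common level set of all the curvature components. Let $p\in\mathcal Z$. By Fact \ref{fact: analytic}(3), finitely many of these components cut out near $p$ a submanifold of dimension $\dim\g$ containing $\mathcal Z$. On the other hand, $\mathcal Z$ contains the local $\g$-orbit of $p$, which has the same dimension. The three sets therefore coincide near $p$. Hence $\mathcal Z/\mathsf H\to N$ is an injective analytic immersion, with image $\cO_x$ and tangent spaces $\g(y)$.

It remains to see that this map is proper. Let $p_i=q_ih_i\in\mathcal Z$, where the frames $q_i$ converge and $h_i\in\mathsf O$. Then $h_i\mathbf R$ is the curvature jet read in the frame $q_i$, so it converges. As $\mathsf O\mathbf R$ is closed, $h_i$ converges in $\mathsf O/\mathsf H$. Thus $p_i$ converges in $\mathcal Z/\mathsf H$.

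(2) Suppose that $|d\Phi_i(v)|\to\infty$. Write $d_x\Phi_i=k_ia_{s_i}u_i$, where $k_i$ preserves $g$ and $g_0$, and $u_i\in\mathsf U$. Then $s_i\to+\infty$ and $a_{s_i}u_i\mathbf R$ is bounded. The tensor $u_i\mathbf R$ has no component of negative weight, and it has the same component $\mathbf R^0$ of weight zero as $\mathbf R$. Hence $u_i\mathbf R\to\mathbf R^0$. So $u\mathbf R=\mathbf R^0$ for some $u\in\mathsf U$, and $u^{-1}\mathsf Au\subset\mathsf H$. Then $u^{-1}\ell'$ is a second stable line, a contradiction.
\end{proof}

\section{Incomplete orbits}\label{sec: escapes}

For $K\in\g$, let $T_K(x)\in(0,\infty]$ be the forward lifetime of the orbit of $x$. The function $T_K$ is lower semicontinuous. In particular, it is continuous wherever it is infinite, and it is bounded away from zero on compact sets. We call $(K,x)$ an \textit{escape} if $T_K(x)<\infty$. The orbit then eventually leaves every compact subset of $N$.

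In this section we fix an escape $(K,x)$ and write
\[
T=T_K(x),\qquad \phi^t=\phi_K^t,\qquad c(t)=\phi^t(x),\qquad L_t=d_x\phi^t,\qquad A=(\nabla K)_x .
\]
If $P_t$ is parallel transport along $c$, then $L_t=P_te^{tA}$ and $\dot c(t)=P_te^{tA}K(x)$.

\subsection{The direction of an escape}

\begin{lemma}\label{direction}
As $t\to T$, we have $\|L_t\|\to\infty$, and the line $\R L_t^{-1}\tau$ converges to a stable line $\ell=\R v$. The analytic function $t\mapsto g(e^{tA}K(x),v)$ is not identically zero.
\end{lemma}

\begin{proof}
The curve $\sigma_t=P_t^{-1}\tau$ lies in the hyperbolic space of unit future vectors of $T_xN$. Its hyperbolic speed is $|\nabla_{\dot c}\tau|\leq C|\dot c|$, and
\[
|\dot c|^2=g(K(x),K(x))+2g(e^{tA}K(x),\sigma_t)^2 .
\]
We use the Poincar\'e ball model. In an orthonormal basis, write $\sigma_t=m(\xi_t)/(1-|\xi_t|^2)$, where $\xi_t$ lies in the open unit ball of $\R^{n-1}$ and $m(\xi)=(1+|\xi|^2,2\xi)$. The hyperbolic speed equals $2|\dot\xi_t|/(1-|\xi_t|^2)$. Therefore
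\begin{equation}\label{speed}
|\dot\xi_t|\leq C'\Bigl(1-|\xi_t|^2+\bigl|g\bigl(e^{tA}K(x),m(\xi_t)\bigr)\bigr|\Bigr).
\end{equation}
The right side is bounded on $[0,T)$, so $\xi_t$ has a limit $\xi_*$. If $|\xi_*|<1$, then $|\dot c|$ is bounded and $c$ stays in a compact set. Hence $|\xi_*|=1$. Since $L_t^{-1}\tau=e^{-tA}\sigma_t$, the first assertion follows with $v=e^{-TA}m(\xi_*)$, stability being given by Lemma \ref{diverging}.

If the function in the statement vanishes identically, the right side of \eqref{speed} vanishes at $\xi_*$ for every $t$. Then $|\dot\xi_t|\leq C''|\xi_t-\xi_*|$, and $\xi_t$ cannot reach $\xi_*$ in finite time.
\end{proof}

\begin{defi}
The line $\ell=\ell(K,x)$ is the \textit{direction} of the escape. The escape is \textit{transverse} if $K(x)\notin\ell^\perp$.
\end{defi}

\subsection{The hypersurface of an escape}
Put $\Sigma=\exp_x\{w\in\ell^\perp:|w|<\rho\}$.

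\begin{lemma}\label{hypersurface}
The hypersurface $\Sigma$ is lightlike. Suppose that $K$ is transverse to $\Sigma$ at a point $y$. Then there are a local isometry $\Phi$ defined near $y$ with $\Phi^*K=K$, a sign $\epsilon$ and a real number $\theta>0$ such that, for all $y'\in\Sigma$ close to $y$,
\[
T_{\epsilon K}(\Phi(y'))=\theta\qquad\text{and}\qquad \ell(\epsilon K,\Phi(y'))^\perp=d\Phi(T_{y'}\Sigma).
\]
If $y=x$, this holds with $\Phi=\mathrm{id}$ and $\epsilon=1$.
\end{lemma}

\begin{proof}
Define $\Phi_t=\exp_{c(t)}\circ L_t\circ\exp_x^{-1}$ on the image under $\exp_x$ of the convex set $\{|w|<\rho,\ |L_tw|<\rho\}$. This map is analytic, jointly with $t$, and agrees with $\phi^t$ near $x$. By analytic continuation,
\begin{equation}\label{continuation}
\Phi_t^*g=g,\qquad \Phi_t^*K=K,\qquad \partial_t\Phi_t=K\circ\Phi_t .
\end{equation}
Its image lies within $g_0$-distance $1$ of $c(t)$.

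For $t$ close to $T$, let $\ell_t$ be the line $\ell^+$ attached to $L_t$ by \eqref{polar}, and put $\Sigma_t=\exp_x\{w\in\ell_t^\perp:|w|<\rho\}$. We have $\ell_t\to\ell$, so $\Sigma_t\to\Sigma$ smoothly. The domain of $\Phi_t$ contains $\Sigma_t$. At each point of $\Sigma_t$, the norm of $d\Phi_t$ is at least $\|L_t\|/4$, while its restriction to $T\Sigma_t$ has norm at most $4$. By Lemma \ref{diverging}, if $y_t\in\Sigma_t$ tends to $y'\in\Sigma$, then
\begin{equation}\label{normal}
\R\,(d_{y_t}\Phi_t)^{-1}\tau\longrightarrow(T_{y'}\Sigma)^\perp ,
\end{equation}
and this line is lightlike. So $\Sigma$ is lightlike.

Now let $K$ be transverse to $\Sigma$ at $y$. The implicit function theorem gives $t_0<T$ and a smooth function $s(t,y')$, defined for $t\in[t_0,T)$ and $y'\in\Sigma$ near $y$, such that $\phi^{s(t,y')}(y')\in\Sigma_t$ and $s(t,y')\to0$ as $t\to T$. Put $s_0=s(t_0,y)$ and $\Phi=\Phi_{t_0}\circ\phi^{s_0}$. By \eqref{continuation}, the derivatives of $\Phi_t\circ\phi^s$ in $t$ and in $s$ are both equal to $K$. Hence, for $y'$ close to $y$, we have an equality of germs at $y'$,
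\[
\Phi_t\circ\phi^{s(t,y')}=\phi^{\,t+s(t,y')-t_0-s_0}\circ\Phi\qquad(t_0\leq t<T),
\]
and in particular the flow on the right is defined. As $t\to T$, the image of $y'$ leaves every compact set, since it stays within distance $1$ of $c(t)$. So $T-t_0-s_0$ is an endpoint of the interval of definition of the orbit of $\Phi(y')$. We write this number as $\epsilon\theta$. The direction of the escape is given by \eqref{normal}.

If $y=x$, then $s_0=0$ and $\Phi=\phi^{t_0}$ near $x$. The last assertion follows by pulling back by $\phi^{t_0}$.
\end{proof}

\begin{cor}\label{transverse}
If $(K,x)$ is transverse, then $x$ has a neighborhood $\cU$ with the following properties.
\begin{enumerate}
\item On $\cU$, the function $T_K$ is finite and analytic, $dT_K(K)=-1$, and $\ker dT_K=\ell(K,\cdot)^\perp$. Its level sets are totally geodesic, and the one through $x$ is $\Sigma\cap\cU$.
\item The map $\Psi=\phi^T$ is a local isometry on the side $\cU^-=\cU\cap\{T_K>T\}$ of $\Sigma$, and $\Psi(y)$ leaves every compact set as $y$ tends to a point of $\Sigma\cap\cU$.
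\end{enumerate}
\end{cor}

\begin{proof}
Take for $\cU$ a small flow box over $\Sigma$. By Lemma \ref{hypersurface}, we have $T_K(\phi^s(y'))=T-s$ and $\ell(K,\phi^s(y'))^\perp=d\phi^s(T_{y'}\Sigma)$ for $y'\in\Sigma\cap\cU$. So $(K,z)$ is a transverse escape for every $z\in\cU$. The same lemma, applied to $(K,z)$, shows that the level set through $z$ coincides near $z$ with the exponential of its tangent space. It is therefore totally geodesic. For (2), note that $T_K(\Psi(y))=T_K(y)-T\to0$.
\end{proof}

\begin{cor}\label{tangent}
If $(K,x)$ is not transverse, there are points $y_i\to x$ in $\Sigma$ and times $s_i\to0$ such that $\phi^{s_i}(y_i)\in\Sigma$, and $K$ crosses $\Sigma$ transversally at $y_i$ and at $\phi^{s_i}(y_i)$, in opposite directions.
\end{cor}

\begin{proof}
The function $h=g(v,\exp_x^{-1}(\cdot))$ defines $\Sigma$. We have $Kh(x)=0$ and $d_x(Kh)=-g(Av,\cdot)$. By Lemma \ref{direction}, $Av\notin\ell$. So the restriction of $Kh$ to $\Sigma$ is a submersion at $x$. By Lemma \ref{hypersurface} and Corollary \ref{transverse}, $\Sigma$ is totally geodesic where $Kh\neq0$, hence by continuity near $x$. If $c(t)$ stayed in $\Sigma$ for small $t$, then $P_tv$ would be normal to $\Sigma$, and $g(e^{tA}K(x),v)=g(\dot c,P_tv)$ would vanish. This is excluded by Lemma \ref{direction}.

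Choose an analytic curve $y(r)$ in $\Sigma$ with $y(0)=x$ and $Kh(y(r))=r$. The analytic function $h(\phi^s(y(r)))/s$ equals $r$ when $s=0$. Hence
\[
h\bigl(\phi^s(y(r))\bigr)=s\,(r-\alpha(s))\,F(r,s),
\]
where $\alpha$ and $F$ are analytic, $\alpha(0)=0$ and $F(0,0)=1$. By the previous paragraph, $\alpha\not\equiv0$. For small $s>0$, the point $y=y(\alpha(s))$ satisfies $\phi^s(y)\in\Sigma$. The numbers $Kh(y)=\alpha(s)$ and $Kh(\phi^s(y))=-s\alpha'(s)F(\alpha(s),s)$ are non-zero and have opposite signs.
\end{proof}

\section{A completeness criterion}\label{sec: criterion}

Let $\cS\subset\mathbb P(TN)$ be the closure of the set of lines $d\Phi(\ell(K,x))$, where $(K,x)$ is a transverse escape and $\Phi$ is a local isometry defined at $x$. This set is invariant under local isometries and consists of stable lines. By Lemma \ref{hypersurface} and Corollary \ref{tangent}, it contains the direction of every escape, transverse or not. Thus Theorem \ref{main} says that $\cS$ is empty.

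\begin{defi}
A non-empty set $\cC\subset\g$ is \textit{admissible} if $\Phi^*\cC=\cC$ for every local isometry $\Phi$, and $K(x)\notin\ell^\perp$ for all $K\in\cC$, $x\in N$ and $\ell\in\cS_x$.
\end{defi}

\begin{pr}\label{criterion}
If $\g$ has an admissible subset, then $\cS$ is empty.
\end{pr}

\begin{proof}
Suppose that there is a transverse escape, and let $\Sigma$ and $\Psi$ be as in Corollary \ref{transverse}. Fix $K\in\cC$. The field $\Psi^*K$ belongs to $\cC$, so it crosses $\Sigma$. By Corollary \ref{transverse}(2), $K$ is incomplete. Put $T^\pm=T_{\pm K}$. Changing the signs of $K$ and $\cC$ if necessary, we assume that $T^+$ is finite somewhere.

\smallskip\noindent\textbf{Attaching a boundary.}
Every escape of $\pm K$ is transverse. So $T^+:N\to(0,\infty]$ is continuous, and where it is finite it is analytic with
\[
dT^+=-\frac{g(v,\cdot)}{g(v,K)},\qquad \R v=\ell(K,\cdot)\in\cS .
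\]
Since $\cS$ is closed, this expression is bounded over each compact subset of $N$. Hence $T^+$ cannot blow up along a compact path, and it is finite everywhere. Likewise, $T^-$ is either finite and analytic everywhere, or identically infinite.

Put $h=\log(T^-/T^+)$ in the first case and $h=-\log T^+$ in the second. Then $Kh>0$, and $h$ maps every orbit onto $\R$. So the hypersurface $Q=h^{-1}(0)$ meets every orbit exactly once, and the flow identifies $N$ with
\[
\{(q,t)\in Q\times\R:\ -T^-(q)<t<T^+(q)\},\qquad K=\partial_t .
\]
The volume form of $N$ is independent of $t$, so it extends to a smooth form $\mu$ on $Q\times\R$. The closure $\overline N$ of $N$ is a manifold with one or two boundary components, namely the graph $\partial^+$ of $T^+$ and, if $T^-$ is finite, the graph $\partial^-$ of $-T^-$. The inclusion $\partial^+\subset\overline N$ is a homotopy equivalence.

\smallskip\noindent\textbf{Extending the action of $\Gamma$.}
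Let $\gamma\in\Gamma$ and $K'=\gamma^*K\in\cC$, and let $y=(q,T^+(q))\in\partial^+$. Apply Corollary \ref{transverse} to the escape $(K,(q,0))$. Translation by $T^+(q)$ carries $\cU$ onto a neighborhood $\mathcal V$ of $y$ in $Q\times\R$. It carries $\Sigma\cap\cU$ onto $\partial^+\cap\mathcal V$, and restricts to $\Psi:\cU^-\to N\cap\mathcal V$. The translate of $\Psi^*K'\in\cC$ therefore extends $K'$ smoothly to $\mathcal V$, transversally to $\partial^+$.

Choose a small real number $\varepsilon$ such that $\varepsilon K'$ points out of $N$ at $y$. At points of $N$ close to $y$ we have
\[
\gamma=\phi_{\partial_t}^{\varepsilon}\circ\gamma\circ\phi_{K'}^{-\varepsilon}.
\]
The right side is defined and smooth on a full neighborhood of $y$, with values in $Q\times\R$. The same argument applies along $\partial^-$, and to $\gamma^{-1}$. So $\Gamma$ acts on $\overline N$ by diffeomorphisms preserving $\mu$. Passing to a double cover of $M$ if necessary, we assume that it preserves $\partial^+$.

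\smallskip\noindent\textbf{The volume of $M$.}
Consider the bundles $\mathcal E=\Gamma\backslash(N\times\overline N)$ and $\mathcal E^+=\Gamma\backslash(N\times\partial^+)$ over $M$. By their homotopy exact sequences, the inclusion $\mathcal E^+\subset\mathcal E$ is a homotopy equivalence. The pullback of $\mu$ by the second projection descends to a closed $n$-form on $\mathcal E$. This form vanishes on $\mathcal E^+$, because $\dim\partial^+=n-1$, so it is exact. But its pullback by the diagonal section $M\to\mathcal E$ is the volume form of $M$. This contradicts Stokes' theorem.
\end{proof}

\subsection{Invariant foliations}\label{sub: foliations}
One source of admissible sets is Lie's classification in dimension one.

\begin{fact}[{Lie, see \cite[Ch.~2]{Olv}}]\label{fact: Lie}
A finite-dimensional Lie algebra of analytic vector fields on an interval, without common zero, is given in a suitable local coordinate by one of
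\[
\langle\partial_u\rangle,\qquad\langle\partial_u,\ u\partial_u\rangle,\qquad\langle\partial_u,\ \cos u\,\partial_u,\ \sin u\,\partial_u\rangle\cong\mathfrak{sl}(2,\R).
\]
\end{fact}

In the first two cases, we call an element \textit{free} if it is a non-zero element of the nilradical $\R\partial_u$. In the third case, we call it free if it is elliptic. Free elements have no zeros, and isomorphisms of Lie algebras send free elements to free elements.

Let $\F$ be an analytic foliation of codimension one on a connected open set $W\subset N$. Assume that it is invariant under $\g$ and that $\g(x)\not\subset T_x\F$ for all $x\in W$. Let $\g_\F$ be the quotient of $\g$ by the ideal of fields tangent to $\F$. By analyticity, $\g_\F$ acts faithfully on every local leaf space, so Fact \ref{fact: Lie} applies to it. Hence \textit{a Killing field with free image in $\g_\F$ is transverse to $\F$ at every point of $W$.}

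\section{The locally homogeneous case}\label{sec: homogeneous}

\begin{pr}\label{homogeneous}
Theorem \ref{main} holds when $M$ is locally homogeneous.
\end{pr}

In this section $\g(x)=T_xN$ for every $x$, and we assume for a contradiction that $\cS$ is not empty. The cardinality of $\cS_x$ does not depend on $x$.

\subsection{The case of one or two lines}
Here $\cS$ is an analytic covering of the simply connected manifold $N$. So it consists of one or two $\g$-invariant line fields $\ell_i$. On some open set, $\ell_i$ is the image under a local isometry of a line field $\ell(K,\cdot)$ as in Corollary \ref{transverse}. Hence $\ell_i^\perp$ is integrable there, and by analyticity it defines a foliation $\F_i$ of $N$. Let $\cC$ be the set of Killing fields with free image in each $\g_{\F_i}$. Local isometries permute the $\F_i$, so $\cC$ is admissible if it is not empty. This is clear when there is only one line field.

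Suppose that there are two. Fix $x$, and let $B$ be given by Lemma \ref{dichotomy}(1) for the pair $(\ell_1,\ell_2)$. The map $X\mapsto(X(x),(\nabla X)_x)$ embeds $\g$ in $T_xN\oplus\mathfrak{so}(T_xN)$, equivariantly for the boosts. So $\g=\g_{-1}\oplus\g_0\oplus\g_1$ is a sum of eigenspaces of $\operatorname{ad}B$. The isotropy algebra at $x$ preserves both lines, so it lies in $\g_0$. Therefore the eigenspaces $\g_{\pm1}$ are spanned by two fields $X_1,X_2$ with $\R X_i(x)=\ell_i(x)$.

The space $\mathfrak s=\langle X_1,X_2,[X_1,X_2]\rangle$ is an ideal of $\g$. By the Jacobi identity, it is abelian, Heisenberg or isomorphic to $\mathfrak{sl}(2,\R)$. It has non-zero image in both $\g_{\F_i}$, since $g(X_1(x),X_2(x))\neq0$. If $\mathfrak s\cong\mathfrak{sl}(2,\R)$, its elliptic elements belong to $\cC$. Otherwise its image in each $\g_{\F_i}$ is a non-zero nilpotent ideal, hence the nilradical. Any element of $\mathfrak s$ outside the two kernels then belongs to $\cC$. In all cases Proposition \ref{criterion} gives a contradiction.

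\subsection{A warped product structure}
Assume from now on that $\cS_x$ contains at least three lines. They span a Lorentz subspace $E_x$ of dimension $k+1\geq3$. These subspaces form an analytic subbundle $E$, invariant under local isometries. By Lemma \ref{dichotomy}(1), the isotropy algebra at $x$ contains the infinitesimal boost $v\wedge v'$ whenever $\R v,\R v'\in\cS_x$. It therefore contains $\Lambda^2E_x=\mathfrak{so}(E_x)$, acting trivially on $E_x^\perp$.

As in \cite{Zeg}, this leads to a warped product. The $\mathfrak{so}(E_x)$-module $E_x$ has no non-zero invariant vector or linear form, and its invariant bilinear forms are the multiples of $g$. Hence there is a section $\eta$ of $E^\perp$ such that, for all sections $X,X'$ of $E$ and $Y,Y'$ of $E^\perp$,
\[
(\nabla_YY')^{E}=0,\qquad(\nabla_XX')^{E^\perp}=g(X,X')\,\eta,\qquad(\nabla_X\eta)^{E^\perp}=0 .
\]
So both distributions are integrable, the leaves of $E^\perp$ are totally geodesic, and the leaves of $E$ are umbilic with parallel mean curvature. By \cite[Proposition 3]{PR}, these conditions imply that $g$ is locally a warped product $g_1+w^2g_2$. Here $g_1$ is a Riemannian metric and $w$ a function on the factor tangent to $E^\perp$, and $g_2$ is a Lorentz metric on the factor tangent to $E$. By isotropy and local homogeneity, all the leaves of $E$ have the same constant curvature $\kappa$. If $\kappa\neq0$, it follows that $w$ is constant. Rescaling $g$, we assume that $\kappa\in\{-1,0,1\}$.

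Let $X_\kappa$ be the anti de Sitter quadric, Minkowski space or the de Sitter quadric of dimension $k+1$, respectively. Local homotheties of $X_\kappa$ extend uniquely to global ones. Since $N$ is simply connected, the local projections to the second factor glue to a submersion
\[
D:N\to X_\kappa
\]
which is constant along $E^\perp$ and homothetic on the leaves of $E$. For every local isometry $\Phi$ of $N$, there is a homothety $\psi$ of $X_\kappa$ with $D\circ\Phi=\psi\circ D$. Every Killing field $Z$ of $X_\kappa$ lifts to a Killing field $\widehat Z$ of $N$ tangent to $E$, and $\Phi^*\widehat Z=\widehat{\psi^*Z}$.

\subsection{The case of flat or anti de Sitter leaves}
If $\kappa\leq0$, then $X_\kappa$ has Killing fields that are timelike everywhere. One can take a timelike translation, or the rotation of a negative definite plane in $\R^{2,k}$. A timelike vector is never orthogonal to a lightlike line. So the lifts of all everywhere timelike Killing fields form an admissible set, contradicting Proposition \ref{criterion}.

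\subsection{The case of de Sitter leaves}
Now $X_1=\{p\in\R^{1,k+1}:\langle p,p\rangle=1\}$ and $N$ is locally a direct product. For a non-zero lightlike vector $\xi\in\R^{1,k+1}$, put $f_\xi=\langle D,\xi\rangle$. The gradient of $f_\xi$ is tangent to $E$ and projects to $\xi-f_\xi D$, so it never vanishes. We have
\begin{equation}\label{desitter}
g(\nabla f_\xi,\nabla f_\xi)=-f_\xi^2,\qquad\operatorname{div}\nabla f_\xi=-(k+1)f_\xi .
\end{equation}
Moreover, $f_\xi$ is affine along lightlike geodesics tangent to $E$.

Let $\cN$ be the bundle of non-zero future lightlike vectors in $E$. Its fibers are connected, because $k\geq2$. For $v\in\cN$, let $T(v)$ be the forward lifetime of the geodesic $c_v$ with initial velocity $v$. The hypersurface $\Sigma$ of a transverse escape is crossed by some lightlike geodesic tangent to $E$, and the image under $\Psi$ of the part lying in $\cU^-$ is incomplete. Reversing the time orientation if necessary, we may therefore assume that $T$ is finite somewhere.

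\begin{claim}
If $T(v)<\infty$, there is $\xi$ such that $f=f_\xi$ is non-zero at the base point of $v$, and for all $w\in\cN$ near $v$, with base point $y$,
\begin{equation}\label{lifetime}
\frac{f(y)}{T(w)}+df(w)=0 .
\end{equation}
\end{claim}

\begin{proof}
Let $x$ be the base point of $v$. Lifting a transvection of $X_1$ gives $K\in\g$ with $K(x)=v$ and $(\nabla K)_x=0$. Its orbit through $x$ is $c_v$. By Lemma \ref{direction}, the escape $(K,x)$ is transverse. Its direction lies in $E_x$ and projects to a lightlike line $\R\zeta$. So $\Sigma=\{f_\zeta=0\}$ near $x$. Write $D\circ\Psi=\psi\circ D$ and put $\xi=\psi\zeta$, so that $f\circ\Psi=f_\zeta$.

The final part of $c_v$ is the image under $\Psi$ of a geodesic arc in $\cU^-$ that reaches $\Sigma$ transversally at $x$. By continuity, for $w$ near $v$, the geodesic $c_w$ also contains the image under $\Psi$ of an arc reaching $\Sigma$ transversally. By Corollary \ref{transverse}(2), $c_w$ ends at the corresponding time. So $T(w)$ is a positive simple zero of $f(c_w(t))=f(y)+t\,df(w)$, which proves the claim.
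\end{proof}

Together with lower semicontinuity, the claim shows that $1/T$ is continuous on $\cN$, and analytic where it is positive. Let $\mathcal R$ be a component of $\{T<\infty\}$. By analytic continuation and continuity, \eqref{lifetime} holds on the closure of $\mathcal R$ with a single function $f$.

Suppose that \eqref{lifetime} holds on a non-empty open subset of a fiber $\cN_y$. This subset spans $E_y$ and $\nabla f(y)\neq0$, so $f(y)\neq0$. Then $\nabla f(y)$ is timelike by \eqref{desitter}, and $df$ has no zero on $\cN_y$. Hence $T$ is finite at every point of $\overline{\mathcal R}\cap\cN_y$, and all these points belong to $\mathcal R$.

This shows first that $\mathcal R$ is a union of fibers, over an open set $\Omega\subset N$. Applied to $y\in\overline\Omega$, it then shows that $\Omega$ is closed. So $\Omega=N$, the function $f$ has no zero, and $d\log|f|(w)=-1/T(w)$ on $\cN$. Since $df$ vanishes on $E^\perp$, the field $\nabla\log|f|$ is $\Gamma$-invariant. By \eqref{desitter}, its divergence is the non-zero constant $-k$. This is impossible on the compact manifold $M$, and Proposition \ref{homogeneous} is proved. \qed

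\section{The general case}\label{sec: general}

We return to an arbitrary compact analytic $M$, and assume for a contradiction that there is an escape.

\subsection{A natural foliation}

\begin{lemma}\label{unique}
Let $(K,x)$ be an escape.
\begin{enumerate}
\item If $\g(x)$ contains a timelike vector, then $x$ has only one stable line.
\item If the escape is transverse, then $\ell(K,x)$ is the only stable line at $x$ that is not orthogonal to $\g(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that there are two stable lines. By Lemma \ref{dichotomy}(1), $\Gamma\backslash\cO_x$ is a compact analytic submanifold of $M$. Its tangent spaces are isometric to $\g(x)$, which is invariant under a boost and contains a timelike vector. So its components are compact locally homogeneous Lorentz manifolds of dimension at least two. The component of $\cO_x$ through $x$ covers one of them, and $K$ restricts to an incomplete Killing field on it. Lifting this field to the universal cover contradicts Proposition \ref{homogeneous}.

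(2) Put $\ell=\ell(K,x)$, and let $\ell'$ be another such line. The subspace $\g(x)$ is invariant under $a_s^{\ell,\ell'}$, and it is contained neither in $\ell^\perp$ nor in $\ell'^\perp$. So it contains the Lorentz plane $\ell+\ell'$, contradicting (1).
\end{proof}

Let $W^*$ be the union of the sets $\cO_x$ over all transverse escapes $(K,x)$. By Corollary \ref{transverse}, it is open. By Lemma \ref{unique}(2), every $y\in W^*$ has a unique stable line $\ell(y)$ that is not orthogonal to $\g(y)$. The line field $\ell$ is invariant under local isometries. By Corollary \ref{transverse} again, it is analytic, and $\ell^\perp$ is tangent to a foliation $\F$ of $W^*$ with totally geodesic leaves.

\begin{lemma}\label{alltransverse}
Every escape is transverse. For each $X\in\g$, the function $T_X:N\to(0,\infty]$ is continuous, infinite outside $W^*$, and constant on each leaf of $\F$.
\end{lemma}

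\begin{proof}
Suppose that $(K,x)$ is not transverse, and take $y_i,s_i$ as in Corollary \ref{tangent}. By Lemma \ref{hypersurface}, the points $y_i$ and $\phi_K^{s_i}(y_i)$ lie in $W^*$, and $T\Sigma=\ell^\perp$ at both. So $d\phi_K^{s_i}$ sends the tangent space of $\Sigma$ at the first point to the one at the second. For large $i$ it preserves the coorientation of $\Sigma$, being close to the identity. It also preserves $K$. Hence the two crossings have the same direction, a contradiction.

By Corollary \ref{transverse}, $T_X$ is now continuous, and it is locally constant along the leaves wherever it is finite. Each finite level set is thus open and closed in every leaf.
\end{proof}

\subsection{Product structure}
Fix an escape $(K,x)$, and let $W$ be the component of $W^*$ containing $x$. It is invariant under the local flows of $\g$. As in Subsection \ref{sub: foliations}, we form the algebra $\g_\F$ of the foliation on $W$, and choose $Z\in\g$ with free image.

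\begin{pr}\label{product}
After multiplying $Z$ by a non-zero constant, there is a diffeomorphism $W\cong\Sigma_0\times(0,\infty)$, with second coordinate $u$, such that $Z=\partial_u$ and the leaves of $\F$ are the level sets of $u$. In the coordinate $u$, the algebra $\g_\F$ is one of those in Fact \ref{fact: Lie}. Moreover, $u$ tends to infinity at every point of $\partial W$.
\end{pr}

\begin{proof}
The leaf $\Sigma_0$ through $x$ is a component of $\{T_K=T_K(x)\}$. It is thus a properly embedded connected hypersurface of the simply connected manifold $N$, and it separates $N$. The field $Z$ crosses it everywhere in the same direction. So an orbit of $Z$ meets $\Sigma_0$ at most once.

The functions $T_{\pm Z}$ are constant on leaves. Hence, if $\phi_Z^t$ is defined at one point of a leaf, it is defined on the whole leaf and maps it onto a leaf. It follows that the union of the $Z$-orbits through a given leaf is open, and that two such sets are equal or disjoint. As $W$ is connected, the flow gives a diffeomorphism $W\cong\Sigma_0\times I$ with $Z=\partial_u$, where $I$ is an open interval.

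The algebra $\g_\F$ acts on $I$ and contains $\partial_u$ as a free element. If it has dimension two, it contains a field $Y$ with $[\partial_u,Y]=\partial_u$. If it has dimension three, we rescale $Z$ so that $\operatorname{ad}\partial_u$ has eigenvalues $0,\pm i$. In every case $\g_\F$ has the stated form, and its elements extend to complete fields on $\R$.

On $W$, the function $T_K$ is a positive continuous function of $u$, and it tends to zero along the $K$-orbit of $x$. So the projection of this orbit leaves every compact subset of $I$ in finite time. Therefore $I\neq\R$. Changing the sign of $Z$ and translating $u$ if necessary, we get $I=(0,b)$ and $u=T_{-Z}$ on $W$. Since $\partial W$ is disjoint from $W^*$, Lemma \ref{alltransverse} shows that $u\to\infty$ at $\partial W$.

If $b<\infty$, it follows that $W=N$. Then $\cS$ is the line field $\ell$, and the Killing fields with free image in $\g_\F$ form an admissible set. This contradicts Proposition \ref{criterion}, so $b=\infty$.
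\end{proof}

In particular, the leaves in $W$ and the sets $\{u\leq c\}$ are closed in $N$. The gradient $\nabla u$ spans $\ell$, so we can choose the time orientation such that $u$ decreases along future timelike curves. A future timelike curve starting in $W$ then remains in $W$. As the chronological relation is open, $W$ contains the chronological future of every point of $\overline W$.

Let $\Gamma_W$ be the stabilizer of $W$ in $\Gamma$. It acts on the leaf space $(0,\infty)$ by increasing diffeomorphisms that normalize $\g_\F$.

\begin{lemma}\label{cocompact}
For every sequence $y_i\in W$, there are $\gamma_i\in\Gamma_W$ such that a subsequence of $\gamma_iy_i$ converges in $N$.
\end{lemma}

\begin{proof}
After extraction, there are $\gamma_i\in\Gamma$ with $\gamma_iy_i\to z$. A fixed point in the chronological future of $z$ belongs to $\gamma_iW$ for all large $i$, say $i\geq i_0$. These sets are components of $W^*$, so they coincide. Replace $\gamma_i$ by $\gamma_{i_0}^{-1}\gamma_i$.
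\end{proof}

\subsection{The projective case}
Assume that $\g_\F\cong\mathfrak{sl}(2,\R)$. A point of the projective line $\R/2\pi\mathbb Z$ is determined by its isotropy algebra. So each element of $\Gamma_W$ acts on $(0,\infty)$ as the restriction of an increasing lift to $\R$ of a projective transformation. This lift fixes $0$ and commutes with $u\mapsto u+2\pi$, so it fixes $2\pi$.

Thus $\Gamma_W$ preserves $\{u\leq2\pi\}\cong\Sigma_0\times(0,2\pi]$. By Lemma \ref{cocompact}, the quotient $M'$ is a compact oriented $n$-manifold with boundary. The inclusion $\partial M'\subset M'$ is a homotopy equivalence, since this holds for their $\Gamma_W$-covers. This contradicts $H_n(M',\partial M')\neq0$.

\subsection{The affine case}
In the two other cases, $\Gamma_W$ preserves the nilradical $\R\partial_u$. So it multiplies $u$ by positive constants, and it preserves the form $d\log u$.

\begin{lemma}\label{lowerbound}
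The function $|d\log u|$ has a positive lower bound on $W$.
\end{lemma}

\begin{proof}
Suppose that $|d\log u|(y_i)\to0$. By Lemma \ref{cocompact}, we may assume that $y_i\to z$, and then $z\in\partial W$. Let $c$ be a unit future timelike geodesic with $c(0)=z$. For small $s$, we have $c(s)\in W$ if and only if $s>0$. We first bound $|d\log u|$ from below along $c$, and then transfer the bound to the points $y_i$.

\smallskip\noindent\textbf{Along the geodesic.}
For $0<s\leq\varepsilon$, let $v(s)\in\ell(c(s))$ be normalized by $g(v,\dot c)=-1$. Put $\varphi(s)=g(v(s),Z)$ and $U(s)=u(c(s))$. Since $du=g(v,\cdot)/g(v,Z)$, we have $U'=-1/\varphi$, and $\varphi>0$. By the definition of $\ell$, the graph of $\varphi$ is the projection of the relatively compact semianalytic set
\[
\bigl\{(s,v,r):\ 0<s\leq\varepsilon,\ \ \R v\text{ is stable at }c(s),\ \ g(v,\dot c)=-1,\ \ r=g(v,Z)\neq0\bigr\}.
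\]
A function of one variable with bounded subanalytic graph is piecewise monotone \cite[4.1]{DM}. So, after decreasing $\varepsilon$, the function $\varphi$ is monotone. As $U(s)\to\infty$ when $s\to0$, it is non-decreasing. Hence $U(s)\leq U(\varepsilon)+\varepsilon/\varphi(s)$, and
\[
\frac{|U'(s)|}{U(s)}=\frac1{U(s)\varphi(s)}\geq\frac1{U(\varepsilon)\varphi(\varepsilon)+\varepsilon}.
\]

\smallskip\noindent\textbf{Along the leaves.}
Let $v_i\in\ell(y_i)$ satisfy $|v_i|=1$. We may assume that $v_i\to v_\infty$. The functions $s\mapsto g(v_i,\exp_{y_i}^{-1}c(s))$ converge near $0$ to $s\,g(v_\infty,\dot c(0))$, which changes sign. So they have zeros $s_i\to0$. Thus $c(s_i)=\exp_{y_i}(r_ie_i)$, where $e_i\in\ell(y_i)^\perp$, $|e_i|=1$ and $r_i\to0$. The leaf through $y_i$ is totally geodesic and closed in $N$, so it contains the geodesic $\sigma(r)=\exp_{y_i}(re_i)$ for $|r|<\rho$. In particular $s_i>0$ and $u(c(s_i))=u(y_i)$.

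Let $V$ be the parallel field along $\sigma$ with $V(0)=v_i$. It spans $\ell$, so $f=g(Z,V)$ has no zero, and $|du|=|V|/|f|$ along $\sigma$. The linear form $Y\mapsto g(R(\dot\sigma,Y)\dot\sigma,V)$ vanishes on $V^\perp$, because the leaf is totally geodesic. It therefore equals $q\,g(Y,V)$ for some function $q$. Taking $Y=\tau$ shows that $q$ is bounded independently of $i$.

Since $Z$ is a Jacobi field along $\sigma$, we have $f''=qf$. So $p=f'/f$ solves $p'=q-p^2$ on the whole interval $(-\rho,\rho)$. A solution of this equation with sufficiently large $|p|$ blows up within time $\rho/2$, forwards or backwards. Hence $|p|$ is bounded on $[-\rho/2,\rho/2]$, independently of $i$. It follows that $|du|(c(s_i))\leq C|du|(y_i)$. Then $|d\log u|(c(s_i))\to0$, contradicting the first step.
\end{proof}

\medskip\noindent\textbf{End of the proof of Theorem \ref{main}.}
There is a point $y\in W$ at which $\ell(y)$ is the only stable line. Indeed, suppose that $x$ has a second stable line, and let $B$ be given by Lemma \ref{dichotomy}(1). Put $y=\exp_x(v)$, where $v\in\ell(x)$ is small and non-zero. Then $B(y)$ is the velocity of a lightlike geodesic contained in the leaf, so it spans $\ell(y)$. Hence $B(y)$ and $Z(y)$ span a Lorentz plane, and Lemma \ref{unique}(1) applies to the escape $(-Z,y)$.

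The flow $\phi_Z^t$ is defined on $W$ for all $t\geq0$, and it preserves $\nabla u$. By Lemma \ref{dichotomy}(2), $|du|=|\nabla u|$ is bounded along the forward orbit of $y$. But $u\to\infty$ along this orbit, so $|d\log u|\to0$. This contradicts Lemma \ref{lowerbound}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor: GX}]
A finite-dimensional Lie algebra of complete vector fields integrates to an action of a simply connected Lie group \cite{Pal}. By Theorem \ref{main}, this applies to $\g$. If $M$ is locally homogeneous, all the orbits are open, so the action is transitive.

Let $D:N\to X$ be the developing map of a compact $(G,X)$-manifold. The fundamental vector fields of $G$ pull back to Killing fields of $N$, which are complete. So the universal cover of the identity component of $G$ acts transitively on $N$ and on $X$, and $D$ is equivariant. An equivariant local diffeomorphism between homogeneous spaces is a covering.
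\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: geodesic}]
We may assume that the model $X$ is simply connected. It is analytic and geodesically complete, so its local isometries extend to global ones \cite[Ch.~VI, \S6]{KN}. Hence the compact manifold is an $(\Isom(X),X)$-manifold. By Corollary \ref{cor: GX}, its universal cover is isometric to $X$.
\end{proof}

\end{document}
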